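# Power laws and the upper critical dimension of the Bak–Sneppen model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that critical Bak–Sneppen avalanches on $\mathbb Z^d$ are almost surely finite, and that their duration and range satisfy power-law upper and lower bounds, in every dimension. We also identify four as the upper critical dimension. For $d\le4$, mean-field behaviour fails for every symmetric finite neighbourhood. For suitable spread-out neighbourhoods in each $d\ge5$, and for the nearest-neighbour model in large $d$, the critical duration has tail asymptotic to $An^{-1/2}$. The main tool is a spatial version of the branching martingale of Alon, Elboim and Sly.

## 1. Introduction

### The model

Let $N\subset\mathbb Z^d$ be a finite symmetric set containing $0,\pm e_1,\dots,\pm e_d$, and put $K=|N|$. The smallest such set gives the nearest-neighbour model. In the Bak–Sneppen model [BS], each site of a large torus has a fitness. An *update centred at $x$* replaces the fitnesses on $x+N$ by independent $\mathrm{Exp}(1)$ variables. Each update is centred at the site of least fitness. (The usual uniform fitnesses differ by a monotone change of variable.) A *$t$-avalanche* is the stretch between two successive times at which all fitnesses exceed $t$.

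As the torus grows, the law of a $t$-avalanche converges to the following law on $\mathbb Z^d$. Start with all fitnesses equal to $+\infty$, update at $0$, and then always update at the minimum. The *duration* $T_t$ is the first $n\ge1$ such that all fitnesses exceed $t$ after $n$ updates. The *range* $\xi_t$ is the set of sites refreshed by these updates. Put $X_t=|\xi_t|\le KT_t$ and
$$D(t)=\mathbb ET_t,\quad \chi(t)=\mathbb EX_t,\quad \theta(t)=\mathbb P(T_t=\infty),\quad t_c=\sup\{t:D(t)<\infty\}.$$
Write $T_*=T_{t_c}$ and $X_*=X_{t_c}$.

### Previous results

The claim that this model exhibits self-organized criticality has two parts: the system drives itself to the threshold $t_c$, and avalanches at that threshold obey power laws.

Meester and Znamenski [MZ1, MZ2] reduced the first part, on the cycle, to the equality of three thresholds. Hénard [H1] recently settled it for the nearest-neighbour model in every dimension. He proved that $\theta(t)>0$ for $t>t_c$, that $\chi(t)\le10/(t_c-t)$, and that the stationary fitnesses converge to independent $t_c+\mathrm{Exp}(1)$ variables. He notes that his method says little about critical tails.

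The second part was known only for variants. The non-spatial random-neighbour model has duration tail of order $n^{-1/2}$ [FSB, dB]. For the one-sided model on $\mathbb Z$, whose range satisfies a closed equation, Hénard [H2] proved that $X_*<\infty$ almost surely, $\mathbb P(X_*>n)\ge cn^{-1/2}$, $\mathbb EX_*^{1/3}=\infty$ and $\theta(t_c+\varepsilon)\ge c\varepsilon$. To my knowledge, even finiteness of the critical avalanche was open for the original model.

The upper critical dimension has been studied numerically and by scaling arguments. The proposed values are $8$ [DMV], $6$ [CDVV] and $4$ [PMB, BP].

### New results

Constants $c,C>0$ may depend on $d$ and $N$ unless they are called absolute.

**Theorem 1 (power laws).** There is an absolute $\alpha>0$ such that, for all $d$ and $N$, all $n\ge1$ and all $0<\varepsilon\le1$,
$$\frac1{8\sqrt n}\le\mathbb P(T_*>n)\le Cn^{-\alpha},\qquad cn^{-1+\alpha}\le\mathbb P(X_*>n)\le Cn^{-\alpha},$$
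$$c\varepsilon\le\theta(t_c+\varepsilon)\le C\varepsilon^\alpha .$$
In particular, $\theta(t_c)=0$.

**Theorem 2 (no mean-field behaviour for $d\le4$).** Let $N$ be arbitrary, $\varepsilon$ small and $n$ large. If $d\le3$, then
$$D(t_c-\varepsilon)\ge c\,\varepsilon^{-\frac{d+6}{2d+2}},\qquad \mathbb E[T_*\wedge n]\ge c\,n^{\frac{d+6}{3d+8}}.$$
If $d=4$, then
$$D(t_c-\varepsilon)\ge c\,\varepsilon^{-1}|\log\varepsilon|^{1/14},\qquad \mathbb E[T_*\wedge n]\ge c\,n^{1/2}(\log n)^{1/28}.$$
In all these cases $\sqrt n\,\mathbb P(T_*>n)$ is unbounded.

Let $J=\mathbf 1_N/K$. Hats denote Fourier transforms, and $dk$ is normalized Lebesgue measure on $[-\pi,\pi]^d$. Define
$$\kappa=K\int\frac{|\hat J|^3}{(1-\hat J)^{7/3}}\,dk+\max_{v\ne0}\frac{|N\cap(N+v)|}K .$$
This is finite exactly when $d\ge5$.

**Theorem 3 (mean-field behaviour for $d\ge5$).** There is an absolute $\kappa_0>0$ with the following property. If $\kappa\le\kappa_0$, there are $A,\rho_*>0$ such that
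$$\mathbb P(T_*>n)\sim An^{-1/2},\qquad \mathbb P(X_*>n)\sim A\sqrt{\rho_*}\,n^{-1/2},$$
$$\chi(t_c-\varepsilon)\sim\varepsilon^{-1},\qquad D(t_c-\varepsilon)\sim(\rho_*\varepsilon)^{-1},\qquad \theta(t_c+\varepsilon)\asymp\varepsilon .$$
The hypothesis holds if $d\ge5$ and $N=\{0\}\cup S\cup(-S)$, where $S\supseteq\{e_1,\dots,e_d\}$ has distinct subset sums and $|S|$ exceeds an absolute constant.

This covers the nearest-neighbour model for large $d$. In every $d\ge5$ it covers, for example, $S=\{2^je_i:0\le j<m,\ 1\le i\le d\}$ with $m$ large. As in the classical results for percolation, mean-field behaviour is thus proved under a smallness condition. We do not prove it for the nearest-neighbour model all the way down to $d=5$, and we do not determine the exponents for $d\le4$.

### Method

Alon, Elboim and Sly [AES] study a process that repeatedly removes a minimum. They view an excursion below a threshold as a branching process, exposing an individual when it becomes the minimum. This yields a martingale with bounded increments, built from a weighted count of the individuals. Below the critical point, that count is proportional to the expected remaining duration.

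In the Bak–Sneppen model different families collide, so the expected remaining duration is neither explicit nor additive. We show that, for a suitable exploration, it is monotone and subadditive. This still gives a martingale with bounded increments, and with it two-sided variance bounds that enter all three theorems.

## 2. Raising the level

We recall the hierarchical structure of avalanches [M, MZ2, H1]. Run a $t$-avalanche, revealing each fresh value if it is at most $t$, and otherwise revealing only that it exceeds $t$. Call this information $\mathcal H_t$. On $\{T_t<\infty\}$ and given $\mathcal H_t$, the final fitnesses on $\xi_t$ are independent $t+\mathrm{Exp}(1)$ variables. This has two consequences.

**(R1)** As $t$ increases, and while $T_t<\infty$, each $x\in\xi_t$ appends at rate one an independent $t$-avalanche started at $x$.

**(R2)** Let $s<t$ and suppose $T_s<\infty$ almost surely. The $t$-avalanche is a concatenation of $s$-avalanches. Translated to the origin, and recorded with their final fitnesses, these form an i.i.d. sequence stopped at a stopping time $G$. Each one after the first uses up a value in $(s,t]$ left by an earlier one. Hence $G$ is dominated by the total progeny of a Galton–Watson process with offspring law $\mathrm{Bin}(X_s,1-e^{-(t-s)})$.

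By (R2) and Wald's identity, $D(t)<\infty$ whenever $D(s)<\infty$ and $(t-s)\chi(s)<1$. So $t_c>0$, and $\chi(s)\ge1/(t_c-s)$ for $s<t_c$.

For $t<t_c$ and bounded $F$, (R1) gives
$$\frac d{dt}\mathbb EF(\xi,T)=\mathbb E\sum_{x\in\xi}\Big[F\big(\xi\cup(x+\tilde\xi),T+\tilde T\big)-F(\xi,T)\Big],\tag{1}$$
where tildes denote an independent copy. For $F=(T\wedge n)^p$ with $p$ a positive integer, the right side is at most $C_pKD\,\mathbb E(T\wedge n)^p$. By Gronwall's lemma, $T_t$ has all moments. Thus (1) holds, with a continuous right side, whenever $|F|$ is bounded by a polynomial in $T$. It also applies to such functions of the sequence of centres.

Put $L(t,h)=\mathbb E[1-e^{-hT_t}]$. Then we have Maslov's equation [M]
$$\partial_tL=L\cdot\mathbb E[X_te^{-hT_t}],\tag{2}$$
where $Xe^{-hT}=0$ if $T=\infty$. In integrated form, (2) holds for all $t\ge0$. Indeed, $Xe^{-hT}\le K/h$, and $e^{-hT}$ tends to zero along any infinite sequence of appended avalanches.

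For $t<t_c$, let $u(x)=\mathbb P(x\in\xi_t)$, and let $a(x)$ be the expected number of updates centred at $x$. Put
$$b=\mathbf 1_N*a,\qquad q(y)=\sum_x\mathbb P(x,y\in\xi_t)\,u(y-x),\qquad \delta=\chi^{-2}\sum_yq(y)\in[0,1].$$
The functions $u,a,b,q$ are symmetric. Since $b(x)$ is the expected number of refreshes of $x$, we have $u\le b$. Primes denote $t$-derivatives. By (1),
$$a'=u*a,\qquad u'=u*u-q,\qquad D'=\chi D,\qquad \chi'=(1-\delta)\chi^2.\tag{3}$$

We often use the clock $\tau=\log D$, and write a dot for $d/d\tau=\chi^{-1}d/dt$. The ratio $\rho=\chi/D$ starts at $K$ and satisfies
$$\dot\rho=-\delta\rho.\tag{4}$$

**Lemma 4.** We have $\chi^2/5\le\chi'\le\chi^2$. Consequently $t_c<\infty$ and $1\le(t_c-t)\chi(t)\le5$.

*Proof.* We use the ordered-group case of Pollard's sumset inequality; a related count appears in [H1]. For finite $A,B\subset\mathbb Z^d$, let
$$n(A,B)=\#\{(x,z)\in A\times B:x+z\notin A\}.$$
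List $A=\{x_k\}$ and $B=\{z_l\}$ in lexicographic order. For $i\le\min(|A|,|B|)$, the pairs with $\min(k,|B|+1-l)=i$ have $|A|+|B|-2i+1$ distinct sums. At most $|A|$ of these lie in $A$. Summing over $i\le j$ gives
$$n(A,B)\ge j(|B|-j)\qquad\text{for } j\le\min(|A|,|B|).$$

Suppose $|A|\ge|B|$ are both odd. Then $n(A,B)\ge(|B|^2-1)/4$. Also $n(B,A)\ge(|A|^2-1)/4$ if $|A|\le2|B|+1$, and $n(B,A)\ge|A||B|/2$ otherwise. In both cases
$$n(A,B)+n(B,A)\ge(|A||B|-1)/2.$$

For $0<r<1$, the set $A_r=\{u>r\}$ is symmetric and contains $0$, so its size is odd. Moreover $\int_0^1|A_r|\,dr=\chi$. Since $\mathbb P(x\in\xi,\,x+z\notin\xi)\ge(u(x)-u(x+z))_+$, we get
$$\chi'\ge\int_0^1\!\!\int_0^1n(A_r,A_s)\,dr\,ds\ge\frac{\chi^2-1}4\ge\frac{\chi^2}5,$$
using $\chi\ge3$. Integrating gives $(t_c-t)\chi\le5$. The other bounds were shown above. ∎

Almost surely no fitness equals $t_c$, so $T_t\uparrow T_*$ and $X_t\uparrow X_*$ as $t\uparrow t_c$.

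We also need an analogue of the Aizenman–Newman tree-graph bound.

**Lemma 5.** For $t<t_c$, $\ \mathbb P(x,y\in\xi_t)\le\sum_va(v)\,b(x-v)\,b(y-v)$.

*Proof.* Call the left side $P(x,y)$. An appended avalanche can complete the pair by covering both points, or by covering one when the other is already present. Hence
$$P'(x,y)\le\sum_vu(v)\big[P(x-v,y-v)+P(x-v,y)+P(x,y-v)\big].$$
By (3), the claimed upper bound satisfies this relation with equality. The two sides agree at $t=0$. Apply Gronwall's lemma to the supremum of the positive part of their difference. ∎

## 3. The branching martingale

Fix $0<t<t_c$. We explore the avalanche in continuous time, using the locking thresholds of [MZ1]. A function $\ell:\mathbb Z^d\to[0,t]$ records the level up to which each current fitness has been searched for. Let $\ell_x$ equal $0$ on $x+N$ and $t$ elsewhere. The exploration starts from $\ell_0$ and runs as follows.

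- Raise $\ell$ at unit speed on the set where it is minimal, stopping when $\ell\equiv t$.
- Each site being raised *rings* at rate one.
- When $x$ rings, replace $\ell$ by $\ell\wedge\ell_x$.

By lack of memory, the ringing sites have the law of the successive centres after the first. Let $(\mathcal G_r)$ be the filtration of the rings. Let $Q_r(x)$ count the rings at $x$ by time $r$, and let $\Lambda_r(x)$ be the time for which $x$ has been raised. Write $Q_r,\Lambda_r$ for the sums over $x$. Then $Q_\infty=T-1$ and $\Lambda_\infty\le tKT$.

Let $F$ be $T$ or $X$, and put $m(t)=\mathbb EF_t$. By the representation theorem for square-integrable martingales of a marked point process [Br, Ch. VIII],
$$W_r:=\mathbb E[F\mid\mathcal G_r]=m+\sum_x\int_0^rH(x)\,\big(dQ(x)-d\Lambda(x)\big).\tag{5}$$
Here the predictable process $H_r(x)$ is the change in the conditional expectation that a ring at $x$ at time $r$ would cause.

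**Proposition 6.** We have $0\le H\le m$, and
$$\frac{(tm')^2}{D}\le\operatorname{Var}F\le t\,m\,m'.$$

*Proof.* We construct the futures of all states on one probability space. Take a unit-rate Poisson process on $\mathbb Z^d\times[0,t]$. Mark each point $(x,s)$ with an independent $s$-avalanche started at $x$. Let $\mathcal U(\ell)$ be the set of endpoints of chains of points $(x_1,s_1),\dots,(x_j,s_j)$ such that
$$\ell(x_1)<s_1<\dots<s_j$$
and each $x_{i+1}$ lies in the range of the mark of $(x_i,s_i)$.

Concatenating the marks of $\mathcal U(\ell)$ in increasing order of level gives the future of the exploration from $\ell$. To see this, follow the running maximum $s$ of the minimal level. When $s$ is first reached, the sites being raised are those whose initial threshold is at most $s$, together with those refreshed since the start. A ring at that moment starts an $s$-avalanche. When it ends, the search resumes at level $s$, with the range of that avalanche added.

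By definition,
$$\mathcal U(\ell\wedge\ell_x)=\mathcal U(\ell)\cup\mathcal U(\ell_x).$$
So in this coupling a ring at $x$ cannot decrease the final duration or range. It increases them by at most the duration or range of the avalanche formed by the update at $x$ and the marks of $\mathcal U(\ell_x)$. That is a $t$-avalanche. Hence $0\le H\le m$.

Next, changing the ring rate to $\lambda$ produces a $\lambda t$-avalanche. For $\lambda$ near $1$, the likelihood ratio and the inequality $e^y\ge1+y$ give
$$m(\lambda t)=\mathbb E\big[F\lambda^{Q_\infty}e^{-(\lambda-1)\Lambda_\infty}\big]\ge m(t)+(\log\lambda)\,\mathbb E[FQ_\infty]-(\lambda-1)\,\mathbb E[F\Lambda_\infty].$$
The two ends are differentiable in $\lambda$ and agree at $\lambda=1$, so their derivatives agree there. With (5), this yields
$$tm'=\mathbb E[F(Q_\infty-\Lambda_\infty)]=\mathbb E\sum_x\int H(x)\,d\Lambda(x).$$
Therefore $\operatorname{Var}F=\mathbb E\sum_x\int H(x)^2\,d\Lambda(x)\le m\cdot tm'$. The lower bound follows from Cauchy–Schwarz, since $Q_\infty-\Lambda_\infty$ has mean $0$ and variance $D-1$. ∎

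These bounds are analogous to Newman's fluctuation inequality and to the decision-tree inequalities used in percolation. With Lemma 4 they give, for all $t<t_c$ and some $C_1$,
$$\mathbb ET^2\le C_1D^2\chi,\qquad c\,\chi^4/D\le\mathbb EX^2\le C_1\chi^3.\tag{6}$$
(For $t\le t_c/2$, the lower bound holds simply by decreasing $c$.)

## 4. Proof of Theorem 1

**Upper bounds on the tails.** Let $M(h)=\mathbb E[1-e^{-hX_*}]$, with $e^{-\infty}=0$. The ratio $M(h)/h$ is decreasing, and it tends to $\mathbb EX_*=\infty$ as $h\downarrow0$. For small $h$, put
$$\varepsilon=h/M(h),\qquad t=t_c-\varepsilon,\qquad\lambda(s)=he^{(t_c-s)/\varepsilon}\quad(t\le s\le t_c).$$
By (R1), the drift of $e^{-\lambda(s)X_s}$ is at least
$$X_se^{-\lambda X_s}\big(\lambda/\varepsilon-M(\lambda)\big).$$
This is nonnegative because $\lambda\ge h$, so the process is a bounded submartingale. Put $Y=ehX_t$. Then $\mathbb E[e^{-hX_*}\mid\mathcal H_t]\ge e^{-Y}$, and therefore
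$$M(h)\le\mathbb E[1-e^{-Y}],\qquad eh\frac{dM}{dh}\ge eh\,\mathbb E[X_te^{-hX_*}]\ge\mathbb E[Ye^{-Y}].$$
By Lemma 4, $\mathbb EY\le5eh/\varepsilon\le14M(h)$. For every $y\ge0$ we have $1-e^{-y}\le y/28+e^{28}ye^{-y}$. Hence
$$M\le\frac M2+e^{29}h\frac{dM}{dh}.$$
Integrating gives $M(h)\le Ch^{\alpha_0}$, where $\alpha_0=e^{-29}/2$. Thus $\mathbb P(X_*>n)\le Cn^{-\alpha_0}$.

Now let $t=t_c-\varepsilon$ for any small $\varepsilon$. By (3) and Lemma 4, $D(t)\le C\varepsilon^{-5}$. By (R1), $\mathbb P(T_*\ne T_t)=\mathbb E[1-e^{-\varepsilon X_t}]\le M(\varepsilon)$. So
$$\mathbb P(T_*>n)\le C\varepsilon^{-5}/n+C\varepsilon^{\alpha_0}.$$
Take $\varepsilon=n^{-1/6}$ and $\alpha=\alpha_0/6$.

**Lower bound for the duration.** Take $F=T$ in (5) and let $Y_r=W_r/D$. This martingale starts at $1$, has jumps in $[0,1]$, and ends at $T_t/D$. Let $\nu$ be the first time at which $Y\ge3\sqrt n$. Optional stopping gives
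$$1\le(3\sqrt n+1)\,\mathbb P(\nu<\infty)+\mathbb E\min(T_*/D,\,3\sqrt n).$$
The last term tends to $0$ as $t\uparrow t_c$, because $T_*<\infty$ almost surely.

Let $\nu_1$ be the time of the $n$th ring after $\nu$, or $\infty$ if there is none. On $\{\nu<\infty\}$,
$$\mathbb E[(Y_{\nu_1}-Y_\nu)^2\mid\mathcal G_\nu]\le\mathbb E[\Lambda_{\nu_1}-\Lambda_\nu\mid\mathcal G_\nu]\le n.$$
If $T_t\le n$, then $\nu_1=\infty$ and $Y_{\nu_1}\le n/D\le\frac32\sqrt n$ for $t$ near $t_c$. By Chebyshev's inequality, this has conditional probability at most $4/9$. Letting $t\uparrow t_c$,
$$\mathbb P(T_*>n)\ge\frac{5/9}{3\sqrt n+1}\ge\frac1{8\sqrt n}.$$

**Lower bound for the range.** Choose $t$ with $\chi(t)=2\,\mathbb E[X_*\wedge n]+K$, so that $\chi\le Cn^{1-\alpha}$. Then $\mathbb E[X_t;X_t>n]\ge\chi/2$. Cauchy–Schwarz and (6) give $\mathbb P(X_*>n)\ge1/(4C_1\chi)$.

**Bounds on $\theta$.** Apply (R2) with levels $t_c$ and $t_c+\varepsilon$, and let $p$ be the survival probability of the dominating process. Since $1-p+pe^{-\varepsilon}\ge e^{-\varepsilon p}$,
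$$\theta(t_c+\varepsilon)\le p\le M(\varepsilon p).\tag{7}$$
This proves the upper bound.

For $s<t_c\le t$, Cauchy–Schwarz and (6) give
$$\mathbb E[X_te^{-hT_t}]\ge\mathbb E[X_se^{-hT_t}]\ge\chi(s)-\big(C_1\chi(s)^3L(t,h)\big)^{1/2}.$$
As long as $L\le1/(4C_1K)$, we may choose $s$ with $\chi(s)=1/(4C_1L)$. Then (2) gives $\partial_tL\ge1/(8C_1)$. Thus $L(t_c+\varepsilon,h)\ge c\varepsilon$, uniformly in $h$. Let $h\downarrow0$. ∎

## 5. Proof of Theorem 2

Put $R^2=D^2/\chi\ge1/K$ and $\sigma_p=\sum_x|x|^pu(x)$. Since $\rho$ is nonincreasing,
$$\int_0^tD(s)^2\,ds=\int_0^t\frac{D'(s)}{\rho(s)}\,ds\le R^2.$$
From $u'\le u*u$ and symmetry, $\sigma_2'\le2\chi\sigma_2$ and $\sigma_4'\le2\chi\sigma_4+6\sigma_2^2$. From $a'=u*a$, we get $\sum|x|^2a(x)=D\int_0^t\sigma_2$. Hence
$$\sigma_2\le CD^2,\qquad\sigma_4\le CD^2R^2=C\chi R^4,\qquad\sum_x|x|^2b(x)\le CDR^2.\tag{8}$$

**The mean duration for $d\le3$.** By Minkowski's inequality and Cauchy–Schwarz,
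$$\mathbb EX^2\le\Big(\sum_x\sqrt{u(x)}\Big)^2\le\Big(\chi+\frac{\sigma_4}{R^4}\Big)\sum_x\frac1{1+|x|^4/R^4}\le C\chi R^d.$$
Comparing with the lower bound in (6) gives
$$\chi^{d+6}\le CD^{2d+2}.\tag{9}$$
Since $\chi(t_c-\varepsilon)\ge1/\varepsilon$, the bound on $D$ follows.

**The mean duration for $d=4$.** Let $g(z)=\sum_x\mathbb P(x,x+z\in\xi)$. This function is nondecreasing in $t$, and
$$0\le g\le\chi,\qquad\hat g=\mathbb E|\hat{\mathbf 1}_\xi|^2\ge0,\qquad\sum_zu(z)g(z)=\delta\chi^2.$$
Differentiate the last identity, drop the term containing $g'$, and use (3):
$$(\delta\chi^2)'\ge\sum_z(u*u-q)(z)\,g(z)\ge\int\hat u^2\hat g\,dk-\delta\chi^3.\tag{10}$$

By (6), $\hat g(0)=\mathbb EX^2\ge c\rho^4D^3$. By Lemma 5, $g\le D\,(b*b)$, so (8) gives $\sum|z|^2g(z)\le CD^4/\rho$. Now use $1-\cos y\le y^2/2$ and $\rho\le K$. For small enough $c$, on the ball $|k|^2\le c\rho^5/D$ we have $\hat g\ge\hat g(0)/2$ and $\hat u\ge\chi/2$. Since the integrand in (10) is nonnegative everywhere,
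$$\int\hat u^2\hat g\,dk\ge c\,\chi^2\cdot\rho^4D^3\cdot(\rho^5/D)^2=c\,\chi^3\rho^{13}.$$
As $\chi'\le\chi^2$, (10) now implies $\dot\delta+3\delta\ge c\rho^{13}$. Integrate in $\tau$, using (4), $\delta\le1$ and the monotonicity of $\rho$:
$$c\rho^{13}\log D\le1+3\log(K/\rho)\le3K/\rho.$$
Therefore
$$\rho\le C(\log D)^{-1/14}.\tag{11}$$
Since $D=\chi/\rho$ and $\chi(t_c-\varepsilon)\ge1/\varepsilon$, the bound on $D$ follows.

**The critical duration.** For large $n$, choose $t$ with $n=C_1D\chi$. Since $(T-n)_+\le T^2/(4n)$, (6) gives
$$\mathbb E[T_*\wedge n]\ge D-\frac{\mathbb ET_t^2}{4n}\ge\frac34D.$$
If $d\le3$, then $n\le CD^{(3d+8)/(d+6)}$ by (9). If $d=4$, then $n\le CD^2(\log D)^{-1/14}$ by (11). Solving for $D$ gives the stated bounds. Both are incompatible with $\mathbb P(T_*>n)=O(n^{-1/2})$. ∎

## 6. Proof of Theorem 3

### 6.1 The overlap is summable

In this subsection all constants are absolute. We use a continuity argument of the kind familiar from the lace expansion.

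**Proposition 7.** If $\kappa$ is small enough, then $\rho\ge0.9K$ and $\delta\le D^{-1/5}$ for all $t<t_c$.

*Proof.* Put $\eta=1/400$ and
$$\Delta=\frac{(b*b*b)(0)}{K^2D},\qquad B=\frac1K\sup_{v\ne0}(b*b)(v).$$
Both are continuous in $t$, and both are at most $C\kappa$ at $t=0$. Suppose that on $[0,t_1]$, where $t_1<t_c$,
$$\Delta\le\eta D^{-1/5},\qquad B\le\eta.\tag{12}$$
We show that the same bounds then hold there with $C\kappa$ in place of $\eta$. If $C\kappa<\eta$, continuity gives (12) on all of $[0,t_c)$, and Step 1 below gives the proposition.

*Step 1: the overlap.* Let $\pi$ be the pointwise product $b\cdot(b*b)$, so that $\sum\pi=K^2D\Delta$. Lemma 5 and $u\le b$ give $q\le a*\pi$. Hence $\delta\le\Delta K^2/\rho^2$.

By (4), $d(\rho^2)/d\tau\ge-2K^2\Delta$, so $\rho^2\ge(1-10\eta)K^2$. It follows that
$$\rho\ge0.9K,\qquad\delta\le2\eta D^{-1/5},\qquad\int\delta\,d\tau\le10\eta,\qquad t=\int\frac{d\tau}{\rho e^\tau}\le\frac2K.\tag{13}$$

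*Step 2: a Fourier bound.* Fix $k\ne0$. For symmetric summable $\varphi\ge0$, write
$$[\varphi]=\sum_x(1-\cos k\cdot x)\,\varphi(x).$$
Then $[\varphi*\psi]\le[\varphi]\sum\psi+[\psi]\sum\varphi$. Define
$$f=1-\hat u(k)/\chi,\qquad f_0=1-\hat J(k)>0,\qquad\Phi=f_0+\int_0^\tau f\,d\tau .$$
Thus $f\ge0$ starts at $f_0$. By (3), $\hat a=D\exp(-\int_0^\tau f)$. Since $[b]=K(D-\hat J\hat a)$, we obtain
$$K[a]\le[b]\le KD\Phi.$$
The weight $1-\cos k\cdot x$ vanishes at $x=0$, so (12) gives $[\pi]\le\eta K[b]$. Therefore
$$[q]\le\eta K^2D\,[a]+D\,[\pi]\le2\eta K^2D^2\Phi\le3\eta\chi^2\Phi.$$
Also $[q]\le2\delta\chi^2$. By (3),
$$\dot f=f(1-f)+\delta f-[q]/\chi^2\ \ge\ f(1-f)-\min(3\eta\Phi,\,2\delta).\tag{14}$$

Consider first the initial period, possibly empty, during which $f<1/2$. Throughout it, $\Phi<3f$. Indeed, this holds initially, and at a first time of equality (14) would give $3\dot f-\dot\Phi\ge(\frac12-27\eta)f>0$, which is impossible. Thus $\dot f\ge(1-18\eta)f(1-f)$ during this period. Its length in $\tau$ is therefore at most $\frac{21}{20}\log_+(1/f_0)$.

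After this period, $y=(1-f)_+$ satisfies $\dot y\le-y(1-y)+2\delta$ almost everywhere. By (13), $y\le\frac12+20\eta\le\frac34$. Integrating the same inequality then gives $\int y\,d\tau\le3$.

Since $\hat a=\exp\int_0^\tau(1-f)$, we conclude that
$$0<\hat a(k)\le C\big(1-\hat J(k)\big)^{-21/20}.\tag{15}$$

*Step 3: improving (12).* Use $\hat a\le D$, (15), and $\frac{11}5\cdot\frac{21}{20}<\frac73$:
$$\Delta=\frac KD\int\hat J^3\hat a^3\,dk\le KD^{-1/5}\int|\hat J|^3\hat a^{11/5}\,dk\le C\kappa D^{-1/5}.$$
Every update after the first uses up a previously drawn value that is at most $t$. Each draw has probability at most $t$ of producing such a value. Hence $a\le\mathbf 1_{\{0\}}+tb$, and so $b\le\mathbf 1_N+t\,\mathbf 1_N*b$. Applying this twice and using $\mathbf 1_N\le b$,
$$b*b\le\mathbf 1_N*\mathbf 1_N+2t\,\mathbf 1_N*b*b.$$
Away from $0$, the first term is at most $\kappa K$. By (13) and (15), the second is at most $4K^2\int|\hat J|^3\hat a^2\,dk\le C\kappa K$. Thus $B\le C\kappa$. ∎

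### 6.2 Moments

Write $\varepsilon=t_c-t$. By Proposition 7 and (4), $\rho$ decreases to some $\rho_*>0$, with $\rho-\rho_*=O(D^{-1/5})$. Since $(1/D)'=-\rho$,
$$1/D=\rho_*\varepsilon\,\big(1+O(\varepsilon^{1/5})\big).\tag{16}$$
This proves the asymptotics of $D$ and $\chi$.

Let $S_p=\mathbb ET^p$. By (6) and $X\le KT$, we have $S_2\asymp D^3$. By (1),
$$S_2'=\chi S_2+2D\,\mathbb E[XT],\qquad S_3'=\chi S_3+3D\,\mathbb E[XT^2]+3S_2\,\mathbb E[XT].\tag{17}$$
Thus $\dot S_3\le(1+3K/\rho)S_3+CD^5$. As $1+3K/\rho\le13/3<5$, we obtain $S_3\le CD^5$.

Next we show that $U=X-\rho_*T$ satisfies
$$\mathbb E|U|\le CD^{19/20}.\tag{18}$$
Apply (R2) with $D(s)=D(t)^{1/4}$. Let $X^+\ge X_t$ be the sum of the range sizes of the constituent $s$-avalanches. Wald's identities give $\mathbb EG=D(t)/D(s)$ and
$$\mathbb E[X^+-X_t]=(\rho(s)-\rho(t))D(t),$$
$$\mathbb E\big(X^+-\rho(s)T_t\big)^2=\mathbb EG\cdot\mathbb E\big(X_s-\rho(s)T_s\big)^2\le CD(t)^{3/2}.$$
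Together with $\rho(s)-\rho_*\le CD(t)^{-1/20}$, these prove (18).

Since $|U|\le KT$, we have $|\mathbb E[UT]|\le(KS_3\,\mathbb E|U|)^{1/2}\le CD^{3-1/40}$. So (17) becomes $\dot S_2=3S_2+O(D^{3-1/40})$. Hence
$$S_2/D^3\longrightarrow V\in(0,\infty)\qquad(t\uparrow t_c).\tag{19}$$

### 6.3 Critical tails

By (2) and (18), uniformly in $h$,
$$\partial_tL=L\,\big(\rho_*\partial_hL+O(\varepsilon^{-19/20})\big).$$
This is Burgers' equation with an error that is integrable in $t$. We follow its characteristics.

Fix a small $h>0$ and put $\mu=L(t_c,h)$. By Theorem 1, $\mu\to0$ as $h\to0$. Solve $\lambda'=-\rho_*L(t,\lambda)$ backwards from $\lambda(t_c)=h$, and put $y(t)=L(t,\lambda(t))$. Then $(\log y)'=O(\varepsilon^{-19/20})$, so $y=\mu(1+O(\varepsilon^{1/20}))$. Integrating the equation for $\lambda$ and using (16),
$$\lambda=h+y/D+O(\mu\varepsilon^{21/20}).\tag{20}$$

Take $\varepsilon=\mu^{40/41}$. Then the error in (20) is $o(\mu^2)$, and $yD\to0$.

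For a small fixed $c$, the bound $L(t,z)\ge zD-z^2S_2/2$ gives $L(t,z)\ge zD/2$ whenever $z\le c/D^2$. Since $L$ increases in $z$ and $yD\to0$, it follows that $\lambda\le c/D^2$, and then that $\lambda D^2\le2yD\to0$. By Taylor's formula and (19),
$$y=\lambda D-\tfrac12\lambda^2S_2+O(\lambda^3D^5)=\lambda D-\big(\tfrac V2+o(1)\big)\lambda^2D^3.$$
Thus $\lambda D\sim y\sim\mu$ and $\lambda-y/D\sim V\mu^2/2$. Comparing with (20), we get $h\sim V\mu^2/2$, that is,
$$L(t_c,h)\sim\sqrt{2h/V}.\tag{21}$$

For the range, let $M(t,h)=\mathbb E[1-e^{-hX_t}]$. By (1) and $ze^{-z}\le1-e^{-z}$,
$$0\le\partial_tM\le M^2/h,\qquad0\le\partial_tL\le KL^2/h.$$
Take $\varepsilon=h^{0.51}$. Between levels $t$ and $t_c$, both $1/M(\cdot,h)$ and $1/L(\cdot,\rho_*h)$ change by $O(\varepsilon/h)=o(h^{-1/2})$. By (18),
$$|M(t,h)-L(t,\rho_*h)|\le h\,\mathbb E|U|=o(h^{1/2}).$$
Hence $M(t_c,h)\sim\sqrt{2\rho_*h/V}$.

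Karamata's Tauberian theorem [F, XIII.5] states that, for $Z\ge0$, the relation $\mathbb E[1-e^{-hZ}]\sim c\sqrt h$ as $h\downarrow0$ implies $\mathbb P(Z>n)\sim c/\sqrt{\pi n}$. This gives both tail asymptotics, with $A=\sqrt{2/(\pi V)}$.

Finally, (7) now gives $p\le C\sqrt{\varepsilon p}$, so $\theta(t_c+\varepsilon)\le C\varepsilon$. The matching lower bound is in Theorem 1.

### 6.4 The examples

Let $d\ge5$, and let $S\supseteq\{e_1,\dots,e_d\}$ have distinct subset sums. Equivalently, $S$ satisfies no nontrivial relation with coefficients in $\{0,\pm1\}$. Then $K=2|S|+1$ and $K\hat J=1+2\sum_{v\in S}\cos k\cdot v$. Constants here are absolute.

We use Rudin's Riesz product argument. Since $e^{\lambda z}\le\cosh\lambda+z\sinh\lambda$ for $|z|\le1$,
$$\int e^{\lambda\sum_{v\in S}\cos k\cdot v}\,dk\le\int\prod_{v\in S}(\cosh\lambda+\sinh\lambda\,\cos k\cdot v)\,dk=(\cosh\lambda)^{|S|}\le e^{\lambda^2|S|/2}.$$
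It follows that $\int|\hat J|^3dk\le CK^{-3/2}$, and that $\{\hat J>1/2\}$ has measure at most $Ce^{-cK}$.

Also $1-\hat J\ge c(k_1^2+\dots+k_5^2)/K$, so $\int(1-\hat J)^{-12/5}dk\le CK^{12/5}$. Split the integral in $\kappa$ according to whether $\hat J>1/2$, and apply Hölder's inequality on that set. The first term of $\kappa$ is at most
$$CK^{-1/2}+CK^{10/3}e^{-cK/36}.$$

For $v\ne0$, $|N\cap(N+v)|$ counts the ordered representations $v=x+y$ with $x,y\in N$. At most one has $x=y$. If there is one with $x\ne y$, every other such representation must use an element of $\{\pm x,\pm y\}$, since otherwise we obtain a forbidden relation. So there are at most nine in all.

Thus $\kappa\le CK^{-1/2}$, which is less than $\kappa_0$ when $|S|$ is large. ∎
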